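\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmGL}{Theorem (Gomez Lopez)}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
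\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oV}{\mathring{V}}
\newcommand{\hq}{/\!\!/}

\title[The PL Madsen--Weiss theorem]{Highly connected PL cobordisms and the PL Madsen--Weiss theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gomez Lopez showed that the classifying space of the piecewise linear cobordism category is the infinite loop space $\Omega^{\infty-1}\Psi_d^{\PL}$. We prove that, for every $d\geq 3$, this remains true for a subcategory of highly connected cobordisms. When $d$ is even, one object in each bordism class suffices, and the connectivity we obtain is optimal. We also prove the PL Madsen--Weiss theorem in every even dimension $2n\geq 4$. It determines the stable homology of the PL homeomorphism group of any compact connected $2n$-manifold with non-empty boundary, with no hypothesis on smoothability or on the fundamental group, and it allows arbitrary tangential structures.
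\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and statement of the main results}

Let $\Cob_d^{\PL}$ be the category of closed PL $(d-1)$-manifolds and PL cobordisms defined in \cite{GL1}. Our starting point is the following counterpart of the theorem of Galatius, Madsen, Tillmann, and Weiss \cite{GMTW}. Its first equivalence is the main theorem of \cite{GL1}, and its second is proven in \cite{GL2}.

\begin{thmGL}
There are weak homotopy equivalences
\[
B\Cob_d^{\PL}\simeq\Omega^{\infty-1}\Psi_d^{\PL}\simeq\Omega^{\infty-1}\MT PL(d).
\]
\end{thmGL}

This theorem was offered in \cite{GL1} as a first step towards a PL version of the Madsen--Weiss theorem \cite{MW}. It does not yet compute anything about the automorphisms of a given manifold, because $\Cob_d^{\PL}$ contains all manifolds at once. Our first result replaces $\Cob_d^{\PL}$ with a much smaller category.

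Each object or morphism $X$ of $\Cob_d^{\PL}$ has a Gauss map $X\to BPL(d)$. Put $n=\lfloor d/2\rfloor$, and define a subcategory $\mathsf{D}_d\subseteq\Cob_d^{\PL}$ as follows.

\begin{itemize}
\item[$\cdot$] If $d=2n+1$, then $\mathsf{D}_d$ consists of the objects and morphisms whose Gauss maps are $n$-connected.
\item[$\cdot$] If $d=2n$, choose in each bordism class one object $P$ whose Gauss map is $(n-1)$-connected. We shall see that this is possible. Let $\cM_P$ be the monoid of cobordisms from $P$ to $P$ which are $(n-1)$-connected relative to each end. Then $\mathsf{D}_d$ is the disjoint union of the monoids $\cM_P$.
\end{itemize}

\begin{thmA}
For every $d\geq 3$, the inclusion $\mathsf{D}_d\hookrightarrow\Cob_d^{\PL}$ induces a weak homotopy equivalence
\[
B\mathsf{D}_d\stackrel{\simeq}{\longrightarrow}B\Cob_d^{\PL}\simeq\Omega^{\infty-1}\Psi_d^{\PL}.
\]
If $d=2n$, this fails for every subcategory whose morphisms are $n$-connected relative to their outgoing boundaries.
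\end{thmA}

In even dimensions we prove more: the loop space of the classifying space has the homology of a single space of morphisms, once this space has been stabilized. Let $B$ be a connected space and $\theta:B\to BPL(d)$ any map. Write $\Cob_\theta$ for the cobordism category of PL manifolds with $\theta$-structure, and $\MT\theta$ for the Thom spectrum of the inverse of the bundle classified by $\theta$. For an object $P$, let $\cN(P)$ be the moduli space of compact $\theta$-manifolds $W$ with boundary $P$ whose structure map $W\to B$ is $n$-connected. If $d=2n$ and $P\neq\varnothing$, boundary connected sum with $S^n\times S^n-\mathrm{Int}\,D^{2n}$ gives maps
\[
\cN(P)=\cN(P^0)\longrightarrow\cN(P^1)\longrightarrow\cN(P^2)\longrightarrow\cdots,
\]
where $P^g$ is $P$ with its $\theta$-structure changed on a disc (see \S\ref{sec.stab}). Recall that a map is \textit{acyclic} if it is a homology isomorphism for every local coefficient system on its target.

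\begin{thmB}
Let $d=2n\geq 4$, let $\theta$ be arbitrary, and let $P$ be a non-empty object with $\cN(P)\neq\varnothing$. Then the map
\[
\hocolim_{g\to\infty}\cN(P^g)\longrightarrow\Omega B\Cob_\theta\simeq\Omega^\infty\MT\theta,
\]
which regards a cobordism as a path, is acyclic.
\end{thmB}

Now let $W$ be a compact connected PL manifold of dimension $2n\geq4$ with boundary $P\neq\varnothing$. Factor its Gauss map as an $n$-connected map $W\to B$, followed by a map $\theta:B\to BPL(2n)$ whose homotopy fibers have $\pi_i=0$ for $i\geq n$. Let $\cG$ be the monoid of homotopy automorphisms of $B$ over $BPL(2n)$ and under $P$. It acts on the space of paths from $\varnothing$ to $P$ in $B\Cob_\theta$, which is a model for $\Omega^\infty\MT\theta$.

\begin{corC}
There is a map
\[
\hocolim_{g\to\infty}BPL_\partial\big(W\#\,g(S^n\times S^n)\big)\longrightarrow(\Omega^\infty\MT\theta)\hq\cG
\]
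which is acyclic onto a path component. If $(W,P)$ is $(n-1)$-connected, then $\cG$ is contractible.
\end{corC}

\subsection{Outline of proof}

The smooth versions of these results rest on parametrized surgery on the morphisms of the cobordism category \cite{GRW1}. That argument works with regular values of height functions in families, and regularity is not an open condition in the PL category \cite[\S1.2]{GL1}. We take a different route, and do surgery in the loop space.

In \S\ref{sec.pairs} we show that $\Omega B\Cob_\theta$ is the classifying space of a category $\cE$ of \textit{pairs} of manifolds with a common boundary. A morphism of $\cE$ glues the same cobordism to both manifolds. This step is formal.

In \S\ref{sec.surgery} we show that $\cE$ may be replaced by the subcategory $\cE^n$ in which both structure maps are $n$-connected. The gain is that $\cE^n$ is a \textit{full} subcategory, so that a simple move suffices. We slit both manifolds along a thickened sphere, and then attach the same handle to both. The same argument shows that the corresponding category $\cT^n$ of single manifolds is contractible.

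Forgetting one of the two manifolds gives a fibration $\cE^n\to\cT^n$ whose fibers are moduli spaces $\cN(M)$. In \S\ref{sec.stability} we show that, for even $d$, the maps between these fibers become homology isomorphisms after stabilization. Since the base is contractible, a stabilized fiber then has the homology of the total space. This is Theorem B, and we give the details in \S\ref{sec.final}.

All geometric constructions are made one germ of a parameter space at a time (Lemma \ref{stalks}). For this reason we only ever need general position in a single fiber.

\subsection{Earlier and related work}

The models for our statements are the theorems of Galatius and Randal-Williams for smooth manifolds \cite{GRW1,GRW2}. If $\theta$ lifts to $BO(2n)$, Theorem B follows from \cite{GRW2} by smoothing theory. Our concern is the general case, in which the manifolds need not be smoothable.

Kupers \cite{Ku} proved homological stability for PL and topological homeomorphism groups of simply connected manifolds. In \cite[\S1.2]{Ku} he proposed reducing the PL cobordism category to highly connected manifolds, in order to compute the stable homology for $W=D^{2n}$. Corollary C contains this computation. Gomez Lopez and Kupers \cite{GLK} determined the homotopy type of the topological cobordism category, and left parametrized surgery to a sequel. We use \cite{GL1}, \cite{GLK}, and \cite{GMTW} to identify classifying spaces with infinite loop spaces, and we do not reprove them.

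Several of our ideas have older sources. The category $\cE$ is an analogue of Quillen's $S^{-1}S$ construction \cite{Gr} and of the construction of Gillet and Grayson \cite{GG}. Contractible spaces of surgery data come from \cite{GMTW,GRW1}, and surgery over a fixed space $B$ is as in \cite{Kr}. The plan of \S\ref{sec.stability}, with its resolutions by discs and its induction on the index of a handle, is that of \cite{GRW2}. We remove double points by a form of Norman's trick \cite{No}. Passing from stability to stable homology by a homology fibration goes back to \cite{MS,Ti}.

For odd $d$ we do not claim that $\mathsf{D}_d$ is as small as possible. Nor do we state a version of Theorem B, since its smooth analogue fails in odd dimensions \cite{Eb}.

\section{Spaces of PL manifolds with tangential structure}

\subsection{Realizations and stalks}

Manifolds and maps between them are PL unless we say otherwise, and $\mathbf{PL}$ is the category of PL spaces of \cite{GL1}. A \textit{PL presheaf} is a functor $\mathcal{F}$ from $\mathbf{PL}^{op}$ to simplicial sets. Presheaves of categories are included by taking nerves, and we suppress the usual strictification of pull-backs. The \textit{realization} of $\mathcal{F}$ is the homotopy colimit of $[q]\mapsto\mathcal{F}(\Delta^q)$. The \textit{stalk} of $\mathcal{F}$ at a point $z$ of a PL space $Z$ is the colimit of $\mathcal{F}(Z')$ over the open neighborhoods $Z'$ of $z$. The \textit{moduli space} of some kind of manifolds is the realization of the presheaf of groupoids of bundles of such manifolds.

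\begin{lemma}\label{stalks}
A map of PL presheaves which is a weak equivalence on every stalk induces a weak equivalence of realizations.
\end{lemma}

\begin{proof}
Realization preserves homotopy colimits, and it sends the presheaf represented by $Z$ to the PL singular complex of $Z$. By \cite{DI}, it therefore sends hypercovers to weak equivalences. By \cite{DHI}, the weak equivalences of the localization at the hypercovers are the local weak equivalences, and these are detected on stalks.
\end{proof}

We use three standard tools freely. The first is the Union Lemma: a compact subset of a fiber of a PL submersion has a product neighborhood, so that proper submersions are bundles \cite[Essay II]{KS}. The second is the Isotopy Extension Theorem for locally trivial isotopies \cite{Hu}. The third is the contractibility of the choices of a collar, of an embedding in $\R^\infty$, and of a tube representing a given germ of a tube.

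\subsection{Tangential structures}

Fix $\theta:B\to BPL(d)$, with $B$ a connected simplicial complex, and let $\xi$ be the microbundle that it classifies. A \textit{$\theta$-structure} on a submersion $W\to Z$ with $d$-dimensional fibers is a microbundle map $\ell_W$ from the vertical tangent microbundle to $\xi$. A \textit{path} of structures is a structure on $[0,1]\times W\to[0,1]\times Z$. Structures and paths can be glued, and pulled back along fiberwise immersions. By the covering homotopy theorem for microbundles, they have the homotopy extension property for closed subpolyhedra of $W$. We say that a $\theta$-manifold is \textit{$j$-connected over $B$} if its map to $B$ is $j$-connected. This is no condition when $j=-1$.

A \textit{$\theta$-immersion} $N\to W$ is a codimension $0$ immersion $f$ together with a path from $\ell_N$ to $f^*\ell_W$. It is a \textit{$\theta$-embedding} if $f$ is injective, and a \textit{matching} if $f$ is a homeomorphism. We use the same terms for families.

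\begin{lemma}\label{immersion}
Let $N$ and $W$ be $\theta$-manifolds without boundary, and let $X_0\subseteq X\subseteq N$ be compact polyhedra with $\dim X\leq j<d$. Suppose we are given a $\theta$-immersion into $W$ near $X_0$. Suppose also that the underlying map $X_0\to W$ and the underlying homotopy of maps to $B$ have been extended over $X$, which is always possible if $W$ is $j$-connected over $B$. Then the $\theta$-immersion extends to a neighborhood of $X$, inducing the given extensions up to homotopy.
\end{lemma}

\begin{proof}
By the covering homotopy theorem, the extensions lift to a microbundle map $TN\to TW$ near $X$ and a path from $\ell_N$ to the pull-back of $\ell_W$, both agreeing with the given data near $X_0$. The theorem of Haefliger and Poenaru \cite{HP} says that, when $\dim X<d$, such a microbundle map can be deformed to the derivative of an immersion, relative to a neighborhood of $X_0$. The homotopy extension property carries the path along.
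\end{proof}

\begin{remark}\label{gp}
\textbf{(General position)} Let $X$ be a compact $j$-manifold, and let $f$ be a $\theta$-immersion defined near the core $X\times 0$ of $X\times\R^{d-j}$. A \textit{perturbation} of $f$ is a map $(x,y)\mapsto f(x,y+u(x))$, with $u$ small and PL. It is regularly homotopic to $f$, so it is again a $\theta$-immersion. Since $f$ is locally injective, the two preimages of a double point of the perturbed core lie in disjoint simplices of a fine triangulation of $X$. The values of $u$ there vary independently, so the usual dimension counts apply to a generic $u$. Thus, given a compact $j$-dimensional polyhedron $Y$ in the target, we have the following.
\begin{itemize}
\item[$\cdot$] If $2j<d$, the perturbed core is embedded and misses $Y$.
\item[$\cdot$] If $2j=d$, it has finitely many double points, none of them in $Y$, and no triple points.
\end{itemize}
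Both statements hold relative to a closed subpolyhedron on which the core is already embedded and misses $Y$.
\end{remark}

\subsection{The category $\Cob_\theta$}

A $\theta$-structure on a closed $(d-1)$-manifold $M$ is a germ along $M\times0$ of a structure on $M\times\R$. Likewise, a compact $\theta$-manifold always comes with the germ of an open $\theta$-manifold around it. We define $\Cob_\theta$ by adding $\theta$-structures to the objects and morphisms of $\Cob_d^{\PL}$. If $\theta$ is the identity of $BPL(d)$, structures are a contractible choice, and we recover $\Cob_d^{\PL}$.

The source and target map of $\Cob_\theta$ is a fibration, and cylinders are weak units. So $\Cob_\theta$ presents an $\infty$-category $\cC$ with the same classifying space (see \cite{ERW} for such non-unital categories). The space $\cC(M,M')$ is the moduli space of $\theta$-cobordisms from $M$ to $M'$, and a cylinder with any structure is invertible. Disjoint union makes $\cC$ symmetric monoidal. Every object $M$ has a dual $\overline{M}$, obtained by reflecting $M\times\R$, with bent cylinders as evaluation and coevaluation. We write $\Omega_{M,M'}$ for the space of paths from $M$ to $M'$ in $B\cC$.

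Recall that $n=\lfloor d/2\rfloor$. We call $K:M\to M'$ \textit{admissible} if the map $B\cup_MK\to B$ from the homotopy pushout is $n$-connected. This holds, for instance, if $(K,M)$ is $(n-1)$-connected. If $W$ is $n$-connected over $B$ and $M\subseteq\partial W$, then $W\cup_MK\to B\cup_MK$ is $n$-connected. Therefore
\begin{equation}\label{admissible}
W\cup_MK\text{ is $n$-connected over $B$}\quad\Longleftrightarrow\quad K\text{ is admissible.}
\end{equation}
For the same reason, admissible cobordisms are closed under composition.

The next statement is a combination of known results. We need it only to name the target in Theorem B and Corollary C.

\begin{proposition}\label{MT}
For even $d\geq4$, there is a weak equivalence $B\Cob_\theta\simeq\Omega^{\infty-1}\MT\theta$.
\end{proposition}

\begin{proof}
Let $d\geq6$, and regard $\xi$ as a topological bundle. By \cite[Theorem B]{GLK}, the topological cobordism category with this structure has classifying space $\Omega^{\infty-1}\MT\theta$. The space of PL structures on a topological $d$-manifold, relative to its boundary, is equivalent to the space of lifts of its Gauss map to $BPL(d)$ \cite[Essay V]{KS}. So the forgetful functor from $\cC$ to the topological category is fully faithful. If $M$ is a topological object, then $M\times\R$ acquires a PL structure, which is isotopic to a product by the Product Structure Theorem \cite[Essay I]{KS}. So the functor is also essentially surjective.

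Now let $d=4$. A cobordism $W$ determines, up to contractible choice, a map $W/\partial W\to[0,1]/\{0,1\}$. By Atiyah duality this gives a point of $\Omega^{\infty-1}W^{-TW}$, and hence of $\Omega^{\infty-1}\MT\theta$. The construction is natural for the inclusion of $W$ in a composite $K'\circ W\circ K$, that is, on the twisted arrow category of $\cC$. It thus defines a map $\alpha_\theta:B\Cob_\theta\to\Omega^{\infty-1}\MT\theta$ which is natural in $\theta$, and which on smooth manifolds is the Pontryagin--Thom map. If $\theta$ lifts to $BO(4)$, then the argument above, with the smoothing theory and product theorem of \cite{BL,HM}, identifies $\cC$ with the smooth category. In that case $\alpha_\theta$ is an equivalence by \cite{GMTW}.

In general, let $B_\bullet$ be the \v{C}ech nerve of $B\times_{BPL(4)}BO(4)\to B$, with structures $\theta_\bullet$. Each $\theta_p$ lifts to $BO(4)$. Each $B_p\to B$ is $4$-connected, because $PL(4)/O(4)$ is $3$-connected \cite[Essay V]{KS}. So the map of nerves $N_q\Cob_{\theta_0}\to N_q\Cob_\theta$ is onto on components. Its \v{C}ech nerve is $N_q\Cob_{\theta_\bullet}$, and hence $\hocolim_pB\Cob_{\theta_p}\simeq B\Cob_\theta$. We also have $\hocolim_p\MT\theta_p\simeq\MT\theta$. The maps $\MT\theta_p\to\MT\theta$ are isomorphisms on negative homotopy groups, so $\Omega^{\infty-1}$ preserves this colimit. Thus $\alpha_\theta$ is a homotopy colimit of equivalences.
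\end{proof}

\section{The equivalence $B\cE(P,P')\simeq\Omega_{P,P'}$}\label{sec.pairs}

For objects $P$ and $P'$, let
\[
\cE(P,P')=\cC_{P/}\times_{\cC}\cC_{P'/}
\]
be the $\infty$-category of cospans $P\to M\leftarrow P'$. A cospan determines a path from $P$ to $P'$ in $B\cC$, and this gives a map $B\cE(P,P')\to\Omega_{P,P'}$ which is natural in both variables.

\begin{theorem}\label{pairs}
The map $B\cE(P,P')\to\Omega_{P,P'}$ is a weak equivalence.
\end{theorem}

\begin{proof}
We write disjoint unions by juxtaposition, and put
\[
Q(P,P')=B\cE(P,P')=\hocolim_{M\in\cC}\ \cC(P,M)\times\cC(P',M).
\]
For a morphism $K$, let $K_+$ and $K_-$ denote precomposition with $K$ in the first and second variable of $Q$ respectively.

\textit{Step 1.} For any object $R$, disjoint union with $R$ defines a functor $\cE(P,P')\to\cE(RP,RP')$. It has a right adjoint, which sends $RP\to M\leftarrow RP'$ to the transposed cospan $P\to\overline{R}M\leftarrow P'$. So it induces an equivalence $\tau_R:Q(P,P')\to Q(RP,RP')$, natural in $P$ and $P'$.

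\textit{Step 2.} Let $K:R'\to R$. The morphisms $K\sqcup\mathrm{Id}_M$ form a natural transformation from $\tau_{R'}$ to $K_+K_-\tau_R$. It follows that
\[
K_+K_-\simeq K_-K_+:Q(RP,RP')\longrightarrow Q(R'P,R'P')
\]
is an equivalence for all $P$ and $P'$.

\textit{Step 3.} We show that $K_+:Q(R,P')\to Q(R',P')$ is an equivalence. Apply $\tau_R$, and then interchange the two factors of the first variable. This identifies our map with
\[
K_+:Q(RR,RP')\longrightarrow Q(R'R,RP'),
\]
which has a left homotopy inverse by Step 2 with $P=R$. Using $\tau_{R'}$ instead identifies our map with
\[
K_+:Q(RR',R'P')\longrightarrow Q(R'R',R'P'),
\]
which has a right homotopy inverse by Step 2 with $P=R'$.

\textit{Step 4.} Both $Q(-,P')$ and $\Omega_{-,P'}$ now invert all morphisms of $\cC$. They therefore correspond to fibrations over $B\cC$, whose total spaces are their homotopy colimits. The second total space is contractible. So is the first, because $\hocolim_P\cC(P,M)$ and $\hocolim_M\cC(P',M)$ are contractible. Hence the natural map is an equivalence on fibers.
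\end{proof}

\section{The inclusion $\cE^n\hookrightarrow\cE$}\label{sec.surgery}

In this section $d\geq 3$ may be even or odd, and we put $r=d-n-1$. Thus $r=n$ for odd $d$, and $r=n-1$ for even $d$. We assume that some finite complex admits an $n$-connected map to $B$.

Fix objects $P^+$, $P^-$, and $P$. Let $\cE^j=\cE^j(P^+,P^-)$ be the full subcategory of $\cE=\cE(P^+,P^-)$ in which both cobordisms are $j$-connected over $B$. Let $\cT^j(P)\subseteq\cC_{P/}$ be the full subcategory of those $V:P\to M$ which are $j$-connected over $B$. Finally, let $\cT^n_\partial(P)\subseteq\cT^n(P)$ be the full subcategory in which $M$ is $r$-connected over $B$.

\begin{theorem}\label{surgery}
\leavevmode
\begin{itemize}
\item[(i)] The map $B\cE^n\to B\cE$ is a weak equivalence.
\item[(ii)] $B\cT^n(P)$ is contractible.
\item[(iii)] $B\cT^n_\partial(P)$ is contractible.
\end{itemize}
\end{theorem}

\subsection{Chains and open pairs}

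For a cobordism $V$ with outgoing boundary $M$, we write $\oV=V-M$.

\begin{definition}
A \textit{chain} $\sigma$ over a PL space $Z$ consists of two filtered bundles of compact $\theta$-manifolds
\[
V_0^\pm\subseteq V_1^\pm\subseteq\dots\subseteq V_p^\pm,\qquad\partial V_i^\pm=P^\pm\sqcup M_i^\pm,\qquad V_i^\pm\subseteq\oV_{i+1}^\pm,
\]
in which the $M_i^\pm$ are locally bicollared, together with a germ of a matching along the subsets $K^\pm=V_p^\pm-\oV_0^\pm$ which respects the filtrations. A \textit{face} of $\sigma$ is obtained by keeping a non-empty set of the $V_i^\pm$ and restricting the matching.
\end{definition}

The moduli space of chains of length $p$ is the homotopy fiber product of $N_p(P^+/\Cob_\theta)$ and $N_p(P^-/\Cob_\theta)$ over $N_p\Cob_\theta$, since matchings model the paths in the latter space. So these moduli spaces form a semi-simplicial nerve for $\cE$. Let $\cS^j(Z)$ be the category of chains over $Z$ in which all fibers of all $V_i^\pm$ are $j$-connected over $B$. A morphism $\sigma\to\tau$ is an isomorphism of $\tau$ with a face of $\sigma$. Interchanging two homotopy colimits, we see that $B\cE^j$ is the realization of the presheaf $\cS^j$.

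By Lemma \ref{stalks}, we may pass to the stalk at a point $z\in Z$, which we also denote by $\cS^j$. From now on, \textit{all families and maps are germs along the fiber over $z$, and all conditions of compactness, disjointness, or connectivity refer to this central fiber.} For bundles of compact manifolds, these germs are the same as germs at $z$.

Our surgery will produce non-compact manifolds, so we need a second category.

\begin{definition}
An \textit{open pair} $U$ consists of two germs of submersions $U^\pm$ with $\theta$-structure and with boundaries $P^\pm$, whose central fibers are homeomorphic to manifolds of the form $\oV$, together with a \textit{matching at infinity}. The latter is a germ of a matching along closed subsets $E^\pm\subseteq U^\pm-P^\pm$ with relatively compact complements, carrying $E^+$ onto $E^-$. Two such germs are identified if they agree along smaller subsets of the same kind.

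A \textit{morphism} $U\to U'$ consists of structure-preserving open embeddings $U^\pm\to U'^\pm$ which are the identity near $P^\pm$, and of a germ of a matching which represents both matchings at infinity. This germ is taken along closed subsets of $U'^\pm$ whose complements are relatively compact in $U^\pm$, with the same identifications as before. Morphisms are composed by gluing matchings.
\end{definition}

Let $\cO^j$ be the category of open pairs in which $U^+$ and $U^-$ are $j$-connected over $B$.

\begin{lemma}\label{cores}
The functor $f:\cS^j\to\cO^j$ given by $\sigma\mapsto(\oV_0^+,\oV_0^-)$ induces a weak equivalence of classifying spaces.
\end{lemma}

\begin{proof}
A \textit{truncation} of $U\in\cO^j$ is a pair of compact subbundles $V^\pm\subseteq U^\pm$, containing $P^\pm$ and $j$-connected over $B$, together with a representative of the matching at infinity along $U^\pm-\oV^\pm$. Write $V<V'$ if $V^\pm\subseteq\oV'^\pm$ and the two representatives agree. Any finite set of truncations has an upper bound. Indeed, remove a small collar of the ends from the central fiber of $U^+$, and remove its image under the matching from $U^-$. What remains are compact deformation retracts, and these extend to bundles by the Union Lemma.

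Let $\mathcal{Y}$ be the category of objects $U\in\cO^j$ with a sequence $V_0<\dots<V_p$ of truncations. A morphism is a morphism in $\cO^j$, followed by passage to a subsequence. The two projections $\mathcal{Y}\to\cO^j$ and $\mathcal{Y}\to\cS^j$ are cocartesian fibrations. A fiber of the first is the category of simplices of the semi-simplicial set of increasing sequences of truncations, and this is contractible by the previous paragraph. The fiber of the second over $\sigma$ is cofiltered, since we can always shrink $U$ to the union of $V_p$ and a small open exterior collar. So both projections are weak equivalences. The inclusions $\oV_0\to U$ give a natural transformation from the composite $\mathcal{Y}\to\cS^j\to\cO^j$ to the first projection, and the lemma follows.
\end{proof}

\subsection{Surgery data}

Fix $j$ with $-1\leq j\leq n-1$, so that $2j+2\leq d$. Write points of $\R^d$ as $(x,y)\in\R^{j+1}\times\R^{d-j-1}$, and use the maximum norm. Put
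\begin{gather*}
G=\{|x|<2,\ |y|<2\},\qquad T=G\cap\{|x|>\tfrac12\},\\
\Sigma_\epsilon=\{|x|=1,\ |y|\leq\epsilon\},\qquad h_\epsilon=\{|x|\leq1,\ |y|<\epsilon\}.
\end{gather*}
We call $\Sigma_\epsilon$ the \textit{slit} and $h_\epsilon$ the \textit{handle} of width $\epsilon$. The \textit{core} $\Sigma_0$ is a $j$-sphere. If $j=-1$, then $T$ is empty and $h_\epsilon$ is an open cube.

\begin{definition}
A \textit{surgery datum} for a chain $\sigma\in\cS^j$ consists of embeddings $e^\pm$ of $T$ in the interiors of $V_p^\pm$ and a path $\lambda$ of structures on $G$, subject to the following conditions.
\begin{itemize}
\item[(S1)] On $T$, the path $\lambda$ runs from the structure pulled back by $e^+$ to the structure pulled back by $e^-$. Thus it defines a matching $e^+(T)\to e^-(T)$.
\item[(S2)] We have $(e^+)^{-1}(K^+)=(e^-)^{-1}(K^-)$, and near this set the matching in (S1) agrees with that of $\sigma$.
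\item[(S3)] For all $i$ and all $\epsilon\leq1$, the polyhedron $M_i^\pm\cup(V_i^\pm\cap e^\pm\Sigma_\epsilon)$ collapses to $M_i^\pm\cup(V_i^\pm\cap e^\pm\Sigma_0)$.
\end{itemize}
The datum \textit{lies in $V_i$} if $e^\pm(T)\subseteq\oV_i^\pm$. In this case, the disc $\{|x|\leq1,y=0\}$ and the two ends of $\lambda$ describe a $(j+1)$-cell attached to each of $V_i^+$ and $V_i^-$, with an extension of the map to $B$. A finite set of data is \textit{sufficient} if, for every $i$, attaching these cells for all its members lying in $V_i$ makes both $V_i^+$ and $V_i^-$ $(j+1)$-connected over $B$.
\end{definition}

A finite set which contains a sufficient set is sufficient. We will prove the next proposition in \S\ref{sec.existence}.

\begin{proposition}\label{existence}
Let $\sigma\in\cS^j$, and let $Y^\pm\subseteq V_p^\pm$ be compact polyhedra of dimension at most $j$. Then there is a sufficient set of data whose cores are pairwise disjoint and miss $Y^\pm$.
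\end{proposition}

A \textit{weight} for $\sigma$ is a function $w$ from the set of data to $[0,1]$ with two properties. Its support is finite and sufficient, and the slits $e_a^\pm\Sigma_{w(a)}$ of the data $a$ in its support are pairwise disjoint on each side. Let $\cW(\sigma)$ be the set of weights, ordered pointwise. If $\tau$ is a face of $\sigma$ with last term $V_q$, we obtain a map $\cW(\sigma)\to\cW(\tau)$ by discarding the data which do not lie in $V_q$. This makes $\cW$ a functor from $\cS^j$ to posets.

\begin{lemma}\label{weights}
Each poset $\cW(\sigma)$ is contractible.
\end{lemma}

\begin{proof}
Take a finite subposet, possibly empty. By Proposition \ref{existence}, there is a sufficient set $A$ whose cores miss each other and the cores of all data occurring in the subposet. Choose $\eta>0$ so small that the same holds for the slits of width $\eta$. Then the order-preserving maps
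\[
w\ \geq\ \min(w,\eta)\ \leq\ \max\big(\min(w,\eta),\,\eta1_A\big)\ \geq\ \eta1_A
\]
contract the subposet inside $\cW(\sigma)$.
\end{proof}

We now describe the surgery. Let $w$ be a weight, and let $v$ be either $0$ or a weight with $v\leq w$. Define $U^\pm(\sigma,v,w)$ in two steps.
\begin{itemize}
\item[$\cdot$] Remove from $\oV_0^\pm$ its intersection with the slit $e_a^\pm\Sigma_{w(a)}$, for every $a$ in the support of $w$.
\item[$\cdot$] For every $a$ lying in $V_0$, add a copy of $h_{v(a)}$. More precisely, glue in the open set $\{|x|<1+\eta,\ |y|<v(a)\}$ by means of $e^\pm_a$ along the part where $|x|>1$. Give it the structure at the corresponding end of $\lambda_a$.
\end{itemize}
The result does not depend on the small number $\eta$. It is Hausdorff because $v\leq w$: the points of the handle with $|x|=1$ correspond to points that were removed in the first step.

\begin{lemma}\label{move}
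$U(\sigma,0,w)$ is an object of $\cO^j$, and $U(\sigma,v,w)$ is an object of $\cO^{j+1}$ if $v$ is a weight. Increasing $v$, decreasing $w$, and passing to a face of $\sigma$ induce morphisms of open pairs, compatibly with composition. There are natural morphisms
\begin{equation}\label{zigzag}
f(\sigma)\longleftarrow U(\sigma,0,w)\longrightarrow U(\sigma,v,w).
\end{equation}
\end{lemma}

\begin{proof}
The central fiber of $U^\pm(\sigma,v,w)$ is the complement of a subpolyhedron in a compact polyhedron. To see this, cut $V_0^\pm$ open along the slits at which handles are added, and attach closed handles. So its ends are collared, and it has the form $\oV$.

By (S2), the matching of $\sigma$ and those of the data glue to a germ along the union of $K^+$ and the slits. This germ is injective on that compact set, so it is a matching between closed neighborhoods of the two unions. We extend it over the handles by the identity map and the paths $\lambda_a$. The complements of the two closed neighborhoods are relatively compact in $U^\pm(\sigma,0,w)$, so we obtain a matching at infinity. Each operation in the statement enlarges $U^\pm$ by parts of $K^\pm$, of slits, or of handles. Restrictions of the matching just constructed turn these enlargements into morphisms, and the same applies to (\ref{zigzag}).

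By (S3) and the uniqueness of regular neighborhoods, the complement in $\oV_0^\pm$ of the slits is homotopy equivalent to the complement of the cores. By general position, $U^\pm(\sigma,0,w)\to V_0^\pm$ is therefore $(d-j-1)$-connected, and $d-j-1\geq j+1$. This proves the first claim. Adding the handles attaches $(j+1)$-cells. So $U^\pm(\sigma,v,w)$ has a $(j+1)$-connected map, over $B$, to the union of $V_0^\pm$ and the corresponding cells. That union is $(j+1)$-connected over $B$ when the support of $v$ is sufficient.
\end{proof}

\subsection{Proof of Theorem \ref{surgery}}

\textit{Part (i).} Since $\cE^{-1}=\cE$, it is enough to show that the inclusion of stalks $\cS^{j+1}\to\cS^j$ is a weak equivalence for $-1\leq j\leq n-1$. Let $I(\sigma)$ be the poset of pairs $v\leq w$ in $\cW(\sigma)$, with $(v,w)\leq(v',w')$ if $v\leq v'$ and $w'\leq w$. Its nerve is a subdivision of the nerve of $\cW(\sigma)$, so it is contractible. If $\widetilde{\cS}$ is the Grothendieck construction of the functor $I$, the projection $\pi:\widetilde{\cS}\to\cS^j$ is then a weak equivalence.

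For $\sigma\in\cS^{j+1}$ the empty set is sufficient, so $0$ is a weight. We obtain functors
\[
\cS^{j+1}\stackrel{\iota}{\longrightarrow}\widetilde{\cS}\stackrel{U}{\longrightarrow}\cO^{j+1}\hookrightarrow\cO^j,\qquad\iota(\sigma)=(\sigma,0,0).
\]
The composite of the first two is $f$. The composite of the last two is homotopic to $f\circ\pi$ by (\ref{zigzag}). Both composites are weak equivalences by Lemma \ref{cores}, and hence so are all three functors. In particular, the inclusion $\pi\circ\iota$ is a weak equivalence.

\textit{Part (ii).} Omit the manifolds with superscript $-$, and all matchings, from the argument above. It then shows that $B\cT^n(P)\simeq B\cC_{P/}$, and $\cC_{P/}$ has an initial object.

\textit{Part (iii).} We continue to work with single manifolds. Let $\cS_\partial\subseteq\cS^n$ consist of the chains in which every $M_i$ is $r$-connected over $B$. Let $\cO_\partial\subseteq\cO^n$ consist of the manifolds whose ends have a collar which is $r$-connected over $B$. The proof of Lemma \ref{cores} shows that $f:\cS_\partial\to\cO_\partial$ is a weak equivalence.

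For $\sigma\in\cS^n$, let $I(\sigma)$ now be the set of compact polyhedra $Y$ in the central fiber of $V_p-P$ such that $\dim Y\leq r$ and $\oV_i-Y\in\cO_\partial$ for all $i$. We order it by reverse inclusion, and we pass to a face by intersecting $Y$ with the last term of the face.

We claim that any compact polyhedron $Y_0\subseteq V_p-P$ of dimension at most $r$ lies in a member of $I(\sigma)$. Remove from $V_p$ a small open collar of $P$. Triangulate the rest so that $Y_0$ and the $M_i$ are subcomplexes, and let $Y$ be the $r$-skeleton. Removing an $r$-dimensional polyhedron from a $d$-manifold gives an inclusion which is $n$-connected. So $\oV_i-Y$ is $n$-connected over $B$. Let $N$ be a regular neighborhood of $M_i\cup(Y\cap V_i)$ in $V_i$. Then $N\to V_i$ is $r$-connected, and the collar $N-(M_i\cup Y)$ has an $n$-connected inclusion in $N$. Since $n\geq r$, the claim follows.

Thus $I(\sigma)$ is cofiltered, and hence contractible. We now repeat the proof of (i), with the functor $(\sigma,Y)\mapsto\oV_0-Y$, the natural inclusion $\oV_0-Y\to\oV_0$, and the section $\sigma\mapsto(\sigma,\varnothing)$ over $\cS_\partial$. This gives $B\cT^n_\partial(P)\simeq B\cT^n(P)$. \qed

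\subsection{Proof of Proposition \ref{existence}}\label{sec.existence}

Each $V_i^\pm$ is compact and $j$-connected over $B$. By our assumption on $B$, finitely many $(j+1)$-cells make it $(j+1)$-connected over $B$ \cite[\S1]{Wa1}. We realize these cells one at a time, adding each new core to $Y^\pm$. By symmetry, it is enough to find a datum which lies in $V_i$, has cores missing $Y^\pm$, and represents a given class $(D^{j+1},S^j)\to(B,V_i^+)$. We first work in the central fiber, and write $\phi$ for the homeomorphism underlying the matching of $\sigma$.

\textit{Step 1.} Give $G$ a structure covering the given map $D^{j+1}\to B$. Lemma \ref{immersion} provides a $\theta$-immersion $e^+$ of a neighborhood of $\Sigma_0$ in the interior of $V_i^+$ which represents the given class. Since $2j<d$, we may perturb it to an embedding whose core misses $Y^+$ and $\phi^{-1}(Y^-\cap K^-)$. By homotopy extension, we can deform the structure on $G$ so that $e^+$ preserves structures near $\Sigma_0$.

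\textit{Step 2.} We now copy this sphere into $V_i^-$. Let $X_0\subseteq\Sigma_0$ be a closed polyhedral neighborhood of $\Sigma_0\cap(e^+)^{-1}(K^+)$, so small that $\phi e^+$ is defined on $X_0$ and sends it into the complement of $Y^-$. Let $X$ be the closure of $\Sigma_0-X_0$. The matching makes $\phi e^+$ a $\theta$-embedding near $X_0$, and it takes $X\cap X_0$ into the interior of $V_0^-$. Since $V_0^-$ is $j$-connected over $B$, Lemma \ref{immersion} extends it to a $\theta$-immersion $e^-$ near $\Sigma_0$ which takes $X$ into the interior of $V_0^-$. After a perturbation relative to $X_0$, it is an embedding whose core misses $Y^-$. Extend its path of structures to a path $\lambda$ on $G$, starting at the structure of Step 1. Conditions (S1) and (S2) now hold near $\Sigma_0$.

\textit{Step 3.} Precompose with a self-embedding of $G$ which fixes $\Sigma_0$ and shrinks $T$ into a small neighborhood of it. Triangulate $\Sigma_1$ so that $|y|$ is linear on simplices and the preimages of all $V_i^\pm$ and $M_i^\pm$ are subcomplexes. If no vertex has $0<|y|\leq\epsilon$, then $\Sigma_\epsilon$ is a derived neighborhood of $\Sigma_0$, and the collapses in (S3) exist. So (S3) holds after we rescale $y$.

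Finally, trivialize the two filtered bundles near $z$ so that $\phi$ is constant. Extend $e^\pm$ as constant families, and extend $\lambda$ by homotopy extension, relative to the parts prescribed by (S1) and (S2). \qed

\section{Stable homological stability}\label{sec.stability}

Throughout this section, $d=2n\geq4$ and $\theta$ is arbitrary.

\subsection{Stabilization}\label{sec.stab}

Embed $S^n\times D^n$ in $\R^{n+1}\times\R^{n-1}$ as the usual tube around the boundary of an $(n+1)$-cube. A structure on $S^n\times D^n$ is \textit{standard} if it extends over $\R^{2n}$. Let $H\cong S^n\times S^n-\mathrm{Int}\,D^{2n}$ be the plumbing of two copies of $S^n\times D^n$. As in \cite{GRW2}, a structure on $H$ is \textit{standard} if it is so on both copies.

Frame $H$ so that on each copy the framing is that of $\R^{2n}$, up to homotopy and a constant matrix. Structures then correspond to maps from $H\simeq S^n\vee S^n$ to the frame bundle of $\xi$, and the standard ones correspond to the null-homotopic maps. So a structure near a disc in $\partial H$ has a standard extension, which is unique up to homotopy. Moreover, reflection in one coordinate reverses the orientation of $H$ and preserves standardness. Together with the disc theorem, this gives the following uniqueness property.
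\begin{itemize}
\item[(U)] Suppose that two copies of $H$ with standard structures are identified, together with their structures, near a disc in the boundary. Then the identification extends to a homeomorphism under which the structures are homotopic relative to a neighborhood of the disc.
\end{itemize}

A \textit{genus one cobordism} is a cobordism of the form $(M\times[0,1])\#(S^n\times S^n)$ whose structure is standard on the summand $H$. Up to a cylinder, it is obtained by gluing $H$ to a disc in either one of its ends. Consider two such cobordisms with the same source, whose summands lie in the same component. By (U) and the disc theorem, they differ by an invertible morphism at the target. The same holds with source and target interchanged.

Let $M$ be an object with a marked disc $D$. Glue a standard $H$ along $D$, mark a disc in the new part of the boundary, and continue. This gives genus one cobordisms $M=M^0\to M^1\to\cdots$. We put
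\[
F(M)=\hocolim_g\cN(M^g),\qquad\Omega(M)=\hocolim_g\Omega_{\varnothing,M^g},
\]
so that there is a map $F(M)\to\Omega(M)$. Let $K:M\to M'$ be an admissible cobordism which is trivial near $D$. Gluing $K$ commutes with the stabilization. So it induces a map $F(M)\to F(M')$, which covers an equivalence $\Omega(M)\to\Omega(M')$.

We call $K$, or the map it induces, a \textit{stable equivalence} if $F(M)\to F(M')$ is a homology isomorphism for every local system pulled back from $\Omega(M')$. Stable equivalences have the two-out-of-three and two-out-of-six properties.

\begin{theorem}\label{stability}
\leavevmode
\begin{itemize}
\item[(i)] A handle of index $k\geq n$, attached away from $D$ and with any $\theta$-structure, is a stable equivalence.
\item[(ii)] Let $D\subseteq P$, and let $V:\overline{P}\to M$ and $K:M\to M'$ be such that $V$ and $K\circ V$ are $n$-connected over $B$. Then $K$ induces a stable equivalence $F(P\sqcup M)\to F(P\sqcup M')$.
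\end{itemize}
\end{theorem}

We will use the following observation twice.

\begin{remark}\label{constant}
Let $X$ be a diagram of spaces indexed by an $\infty$-category with contractible classifying space, and fix a local system on $\hocolim X$. If all maps of the diagram are homology isomorphisms, then so is each map $X(i)\to\hocolim X$. Indeed, the diagram of chain complexes inverts all morphisms, so it is equivalent to a constant diagram.
\end{remark}

\subsection{Resolutions by discs}

Let $0\leq q\leq n$. A \textit{$q$-dimensional model} for $M$ consists of an embedding $c:S^{q-1}\times\R^{d-q}\to M-D$ and a structure on $L=D^q\times\R^{d-q}$. We require the structure to agree with that of $M$ near $\partial L$, when $L$ is attached by $c$ on the side of $M$ on which its null-bordisms lie. For $t\in\R$, put $L_t=D^q\times\{(t,0,\dots,0)\}$.

A \textit{disc} with parameter $t$ in $W\in\cN(M)$ is a germ along $L_t$ of a $\theta$-embedding $L\to W$ which, near the boundary, is given by $c$ and the constant path. Its \textit{core} is the image of $L_t$. A finite set of discs is a \textit{system} if the parameters are distinct, the cores are disjoint, and the complement of the cores is $n$-connected over $B$.

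For a non-empty finite set $A\subseteq\R$, let $\cN_A(M)$ be the moduli space of manifolds in $\cN(M)$ with a system whose set of parameters is $A$. Forgetting discs makes this a contravariant functor of $A$. Let $M_A$ be the new boundary obtained by removing thin tubes around the $L_t$, $t\in A$, from the union of $L$ and a collar of $M$. Gluing the tubes back gives a map $\cN(M_A)\to\cN_A(M)$. It is an equivalence, because germs of tubes may be replaced by tubes, and the paths may be made constant by homotopy extension. Under this equivalence, forgetting a disc corresponds to attaching a $(d-q)$-handle. Stabilizing, we obtain spaces $F_A(M)\simeq F(M_A)$.

\begin{proposition}\label{resolution}
For any model, the map $\hocolim_AF_A(M)\to F(M)$ is a weak equivalence.
\end{proposition}

We postpone the proof until \S\ref{sec.resolution}. The proposition has the following consequence. Suppose that an admissible $K$ is attached to $M$ away from $D$ and from the image of $c$. If $K$ is a stable equivalence when attached to each $M_A$, then it is a stable equivalence when attached to $M$.

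\begin{lemma}\label{genus}
Gluing a standard $H$ along any disc $D'\subseteq M-D$ is a stable equivalence $M\to M'$.
\end{lemma}

\begin{proof}
Suppose first that $D$ and $D'$ lie in the same component. Write $s_g:M^g\to M'^g$ for the cobordisms given by gluing along $D'$, and write $t_g:M^g\to M^{g+1}$ and $t'_g:M'^g\to M'^{g+1}$ for the stabilizations. All of these are genus one cobordisms.

Our local systems come from the path spaces, on which every cobordism acts by an equivalence. So the kernel of the map induced in homology by a cobordism does not change if we compose with an invertible morphism at the target. Likewise, the image does not change if we compose with one at the source. Hence $s_g$ and $t_g$ have the same kernel, which gives injectivity in the colimit. Also $s_{g+1}$ and $t'_g$ have the same image, which gives surjectivity.

In general, choose a $1$-dimensional model which joins the components of $D$ and $D'$. Since $B$ is connected, the required structure on $L$ exists, possibly after we reflect one of its feet. In every $M_A$, the discs $D$ and $D'$ lie in one component. So the lemma follows from Proposition \ref{resolution}.
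\end{proof}

\subsection{Proof of Theorem \ref{stability}}

\textit{Step 1: handles of index $n$.} Let $h=D^n\times D^n$ be the handle. Plumb a copy of $S^n\times D^n$ onto $h$, so that the cocore of $h$ becomes a hemisphere of the sphere. Since $h$ is a ball, we can extend its structure so that this copy is standard. This amounts to attaching a second $n$-handle $h'$. We claim that $h'\circ h$ is a stable equivalence. Applying the claim also to $h'$, we then find that $h$ is a stable equivalence by two-out-of-six.

To prove the claim, extend the attaching map of $h$ to $c:S^{n-1}\times\R^n\to M-D$. Choose the structure on $L$ so that the union of $h$ with $D^n\times D^n\subseteq L$ is a standard $S^n\times D^n$. Restricting to the half-space $y_1>1$ of $\R^n$ gives a model disjoint from $h$.

Let $s$ be slightly smaller than $\min A$, so that $L_s$ lies on the boundary of the first removed tube. In $M_A$, the attaching sphere of $h$ bounds the union of the annulus $c(S^{n-1}\times[0,s]\times0)$ and $L_s$, compatibly with its framing. So $h$ is attached trivially to $M_A$, and together with a neighborhood of this disc it forms a copy of $S^n\times D^n$. Sliding $L_s$ back to $L_0$ inside $L$ shows that this copy is standard. Therefore, attaching $h$ and $h'$ to $M_A$ is the same as gluing a standard $H$ along a disc. The claim follows from Lemma \ref{genus} and Proposition \ref{resolution}.

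\textit{Step 2: handles of index $k>n$.} We use induction on $k$. The cocore of the handle $M\to M'$ gives a model for $M'$ of dimension $q=d-k$. Up to a cylinder, the map to be studied is $F_{\{0\}}(M')\to F(M')$. The poset of non-empty finite subsets of $\R$ is contractible. By Proposition \ref{resolution} and Remark \ref{constant}, it is thus enough to show that $M'_A\to M'_{A'}$ is a stable equivalence when $A'=A-\{t\}$ is non-empty.

Let $t'\in A'$ be a neighbor of $t$ in $A$. Define $\widetilde{M}$ like $M'_A$, but replace the tubes around $L_t$ and $L_{t'}$ with a single regular neighborhood of the union of the $L_s$, for $s$ between $t$ and $t'$. This union is a $(q+1)$-disc, and $\widetilde{M}\to M'_A$ is a handle of index $k-1$. The composite $\widetilde{M}\to M'_A\to M'_{A'}$ is a cylinder. The induction hypothesis now finishes the proof of (i).

\textit{Step 3: part (ii).} Choose a handle decomposition of $V$ on $\overline{P}$, ordered by index. Let $J:M''\to M$ be the union of the handles of index at least $n$, and put $J'=K\circ J$. By (i), $J$ is a stable equivalence, so it is enough to show that $J'$ is one.

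Up to homotopy, $J$ and $J'$ are obtained from $V$ and $K\circ V$ by removing a polyhedron of dimension at most $n-1$. So both are $n$-connected over $B$, and hence $(J',J)$ is $(n-1)$-connected. Since $(J,M'')$ is $(n-1)$-connected, so is $(J',M'')$.

By a theorem of Wall \cite{Wa2}, a $d$-dimensional cobordism which is $m$-connected relative to one end, with $m\leq d-4$, has a handle decomposition on that end with no handles of index at most $m$. If $n\geq3$, this applies with $m=n-1$, and (i) completes the proof.

If $n=2$, we trade handles stably, as in \cite{Qu}. Cancel the $0$-handles of $J'$. For each $1$-handle, choose a loop in the level above the $1$-handles which runs once over that handle, runs over no other, and is null-homotopic in $J'$. This is possible because $(J',M'')$ is $1$-connected. Surgery on these $g$ loops, with suitable framings, turns $J'$ into $J'\#\,g(S^2\times S^2)$. Each surgery inserts a $2$-handle along the loop and another along its meridian, and the first of these cancels the $1$-handle. So the composite of $J'$ with $g$ genus one cobordisms at its incoming end is built from handles of index at least $2$. Genus one cobordisms are built from $2$-handles, so (i) and two-out-of-three complete the proof. \qed

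\subsection{Proof of Proposition \ref{resolution}}\label{sec.resolution}

\textit{Step 1.} By Lemma \ref{stalks}, we may pass to a stalk. For a germ $W$ of a bundle in $\cN(M)$, let $\cK(W)$ be the simplicial complex whose vertices are the germs of families of discs, and whose simplices are the systems. Write $W^g$ for the $g$-fold stabilization of $W$. The homotopy fibers of the map on stalks have the form $\hocolim_g\cK(W^g)$. So we must show that some $\cK(W^g)$ is non-empty, and that each finite subcomplex of $\cK(W)$ is null-homotopic in some $\cK(W^g)$.

Every disc in the central fiber extends to a germ, by local triviality and homotopy extension. A set of germs is a system if and only if it is one in the central fiber. So all our constructions can be made in the central fiber. Since $W$ is $n$-connected over $B$, Lemma \ref{immersion} gives a $\theta$-immersed disc with any prescribed parameter.

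If $q<n$, Remark \ref{gp} makes this disc embedded and disjoint from any finitely many given discs. The condition on complements holds by general position. Thus every finite subcomplex lies in a cone, and we are done. From now on, $q=n$.

\textit{Step 2: overpasses.} Suppose that we have finitely many $\theta$-immersed discs in $W$. Choose an interior point on one sheet of one of the cores. Assume that at most one other sheet passes through this point, and that it meets the chosen sheet nowhere else nearby. We will modify the discs in $W^1$, only near this point, so that the two sheets become disjoint. The chosen sheet will also acquire a \textit{dual sphere}: an $n$-sphere, null-homotopic in $B$, which meets this sheet transversally in one point and is otherwise disjoint from the cores.

Use the tube of the chosen disc to introduce coordinates $(x,y)\in\R^n\times\R^n$ on a small box centered at the point, in which the chosen sheet is $\{y=0\}$. We scale them so that the box contains $S=\{|x|=1,y=0\}$ in its interior. Since $W$ is connected and $n\geq2$, we can join the box to the marked disc $D$ by an arc which misses the cores. Thicken the arc to obtain a ball $\beta$ which contains the box and satisfies $\beta\cap\partial W=D$.

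For a small $\eta>0$, remove from $\beta$ the open $\eta$-neighborhood of $S$, and attach a \textit{new} copy of the handle $\{|x|\leq1+\eta,\ |y|\leq\eta/2\}$ along $|x|=1+\eta$. The result has an evident immersion in $\beta$, and we give it the pulled-back structure. Reroute the chosen sheet through the new handle, and leave the other sheet where it was. The two sheets are now disjoint. Consider the $n$-spheres
\begin{align*}
a&=\partial\{|x|\leq1+3\eta,\ y\in[0,3\eta]\times0\},\\
b&=\partial\{x\in[1-2\eta,1+2\eta]\times0,\ |y|\leq2\eta\},
\end{align*}
where the face $y=0$ of $a$ runs through the new handle. The sphere $b$ is a meridian of $S$, and it is a dual sphere for the rerouted sheet. It meets $a$ transversally in one point.

Surgery on $S$ turns $\beta$ into $\beta\#(S^n\times S^n)$, with $a$ and $b$ as the two factors. Our manifold is the complement of a ball in the result of this surgery. Drill out an arc from this ball to $D$, missing $a$, $b$, and the cores. What remains is a manifold $\beta'\cong H$ with spine $a\cup b$. Its structure is standard, because the immersion carries $a$ and $b$ homeomorphically onto boundaries of flat $(n+1)$-dimensional boxes in $\beta$.

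The manifolds $\beta'$ and $\beta\cup_DH\subseteq W^1$ agree near the disc $\overline{\partial\beta-D}$. By (U), they are homeomorphic relative to this disc, with homotopic structures. Transporting the sheets and $b$ by this homeomorphism gives the required $\theta$-immersed discs and dual sphere in $W^1$. Nothing has changed outside $\beta$. We may iterate the construction, keeping later arcs and boxes away from the dual spheres made earlier.

\textit{Step 3.} Let $Y$ be $n$-connected over $B$, and let $\delta\subseteq Y$ be an embedded core with a dual sphere $b\subseteq Y$. Up to homotopy, $Y$ is obtained from $Y-\delta$ by attaching a meridian $n$-cell, which we may take inside $b$. So $Y\simeq(Y-\delta)\vee b$. Since $b$ is null-homotopic in $B$, the space $Y-\delta$ is a homotopy retract of $Y$ over $B$. Hence $Y-\delta$ is also $n$-connected over $B$.

Now take one immersed disc in general position. Build an overpass at each of its double points, and at one further point. The result is an embedded disc with a dual sphere, and therefore a vertex of some $\cK(W^g)$.

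\textit{Step 4.} Let $\cK_0\subseteq\cK(W)$ be a finite subcomplex. For each vertex $v$ of $\cK_0$, let $v'$ be a perturbation of $v$ by a small generic function which is nowhere zero and equals $(\epsilon_v,0,\dots,0)$ near the boundary. We regard $v'$ as a disc whose parameter exceeds that of $v$ by $\epsilon_v$, and we choose these new parameters distinct from each other and from the old ones. For each simplex $\tau$ of $\cK_0$, the cores of the discs in $\tau\cup\tau'$ are disjoint. By Remark \ref{gp}, the cores of all the $v'$ meet in finitely many double points, which lie off the cores of the old discs.

Build an overpass at each of these double points, and at one further point of each $v'$, always away from the old discs. The old discs are unchanged. The discs $v'\subseteq W^g$ are now pairwise disjoint, and each has a dual sphere which misses all other cores, old and new. Applying Step 3 to one $v'$ at a time, we see that $\tau\cup\tau'$ is a system for each simplex $\tau$ of $\cK_0$, and that the set of all the $v'$ is a system. So the inclusion $\cK_0\to\cK(W^g)$ is contiguous to a map into a single simplex, and it is null-homotopic. \qed

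\section{The equivalence $B\mathsf{D}_d\simeq\Omega^{\infty-1}\Psi_d^{\PL}$}\label{sec.final}

For objects $R$ and $M$, let $\cN(R,M)\subseteq\cC(R,M)$ be the space of cobordisms which are $n$-connected over $B$. By duality, $\cN(R,M)\simeq\cN(\overline{R}\sqcup M)$. Write $M_V$ for the outgoing boundary of $V\in\cT^n(R')$. By (\ref{admissible}), the morphisms of $\cT^n(R')$ are admissible cobordisms. So the projection $\cE^n(R,R')\to\cT^n(R')$ is the left fibration classified by $V\mapsto\cN(R,M_V)$. If $B$ satisfies the finiteness assumption of \S\ref{sec.surgery}, Theorems \ref{pairs} and \ref{surgery} then give an equivalence
\begin{equation}\label{formula}
\hocolim_{V\in\cT^n(R')}\cN(R,M_V)\stackrel{\simeq}{\longrightarrow}\Omega_{R,R'}.
\end{equation}

\subsection{The stable homology}

\begin{proof}[\textbf{Proof of Theorem B}]
Choose $W\in\cN(P)$. Its existence shows that $B$ satisfies the finiteness assumption. Take $R=\overline{P^g}$ and $R'=\overline{P}$ in (\ref{formula}), and pass to the colimit over $g$. We obtain an equivalence
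\[
\hocolim_{V\in\cT^n(\overline{P})}F(P\sqcup M_V)\stackrel{\simeq}{\longrightarrow}\Omega:=\hocolim_g\Omega_{\overline{P^g},\overline{P}}.
\]
Its restriction to $F(P\sqcup M_V)$ is the canonical map to $\Omega(P\sqcup M_V)$, followed by the equivalence given by duality and by concatenation with the reverse of the path $V$.

Fix a local system on $\Omega$. By Theorem \ref{stability}(ii), all maps in the diagram $V\mapsto F(P\sqcup M_V)$ are homology isomorphisms. By Theorem \ref{surgery}(ii), the indexing category is contractible. So each map $F(P\sqcup M_V)\to\Omega$ is a homology isomorphism, by Remark \ref{constant}. Now take $V=W$, for which $M_V=\varnothing$. This shows that $F(P)\to\Omega(P)$ is acyclic. Finally, $\Omega(P)\simeq\Omega B\Cob_\theta\simeq\Omega^\infty\MT\theta$ by Proposition \ref{MT}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary C}]
The fibers of $\theta$ have no homotopy groups in degrees $n$ and higher. So, if a pair $(X,X_0)$ is $(n-1)$-connected, the space of extensions to $X$ of a lift along $\theta$ given on $X_0$ is empty or contractible.

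Let $X$ be the infinite composite $P^0\to P^1\to\cdots$. Every pair $(X,P^g)$ is $(n-1)$-connected. So the automorphisms of $B$ over $BPL(2n)$ and under $X$ are equivalent to those under any $P^g$, and we take them as our model for $\cG$. With this model, the map $F(P)\to\Omega(P)$ is $\cG$-equivariant. It remains acyclic on homotopy orbits, since its homotopy fibers do not change.

By the uniqueness of Moore--Postnikov factorizations, the space of $n$-connected lifts $W^g\to B$ relative to $P^g$ is a $\cG$-torsor. Hence the component of $W^g$ in $\cN(P^g)\hq\cG$ is $BPL_\partial(W^g)$. We have $W^g\cong W\#\,g(S^n\times S^n)$, and the telescope of these components is a component of $F(P)\hq\cG$. If $(W,P)$ is $(n-1)$-connected, then the torsor is contractible, and so is $\cG$.
\end{proof}

\subsection{Proof of the main theorem}

The following statement holds for either parity of $d$, and for every $\theta$ as in \S\ref{sec.surgery}. Let $\cD\subseteq\cC$ be the subcategory whose objects are $r$-connected over $B$, and whose morphisms are admissible when read from target to source.

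\begin{proposition}\label{small}
The map $B\cD\to B\cC$ is a weak equivalence.
\end{proposition}

\begin{proof}
The homotopy fiber over an object $R'$ is $\hocolim_{R\in\cD^{op}}\Omega_{R,R'}$. By (\ref{admissible}), the equivalence (\ref{formula}) is natural in $R\in\cD^{op}$. So the homotopy fiber is
\[
\hocolim_{V\in\cT^n(R')}\ \hocolim_{R\in\cD^{op}}\ \cN(R,M_V).
\]
The inner colimit is the classifying space of a category of cobordisms $R\to M_V$. By (\ref{admissible}) again, this is the full subcategory of $\cC_{/M_V}$ in which the cobordism is $n$-connected and $R$ is $r$-connected over $B$. Duality identifies it with the opposite of $\cT^n_\partial(\overline{M_V})$. Parts (iii) and (ii) of Theorem \ref{surgery} now show that the homotopy fiber is contractible.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
Let $\theta$ be the identity of $B=BPL(d)$. Below degree $d$, the homotopy groups of $B$ are those of $BPL$ \cite[Essay V]{KS}. They are finitely generated and $\pi_1$ is finite, so the finiteness assumption holds. By the theorem of Gomez Lopez, it is enough to compare $B\mathsf{D}_d$ with $B\cC$.

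\textit{Step 1: $d=2n+1$.} Here $r=n$. If $R$ is $n$-connected over $B$ and $K$ is a cobordism with target $R$, then $K\to K\cup_RB$ is $n$-connected. So a cobordism between objects of $\cD$ lies in $\cD$ exactly when it is $n$-connected over $B$. Thus $\mathsf{D}_d$ presents $\cD$, and Proposition \ref{small} applies.

\textit{Step 2: $d=2n$.} By Theorem \ref{surgery}(iii), all the categories $\cT^n_\partial(R)$ are non-empty. So every bordism class contains an object $P$ which is $(n-1)$-connected over $B$. The components of $B\cC$ are the bordism classes. It therefore suffices to show, for any such $P$, that $\Omega B\cM_P\to\Omega_{P,P}$ is a weak equivalence.

The space $\cN(P,P)$ is a two-sided ideal of $\cM_P$. It is non-empty: if $V\in\cT^n_\partial(P)$, then $(V,M_V)$ is $(n-1)$-connected, so the double $e$ of $V$ along $M_V$ lies in $\cN(P,P)$. Let $t\in\cM_P$ be a genus one cobordism. The elements $e$ and $t$ commute in $\pi_0\cM_P$, because both products are $e\#(S^n\times S^n)$.

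Let $\cM_\infty$ be the telescope of right multiplication by $et$ on $\cM_P$. This multiplication takes $\cM_P$ into $\cN(P,P)$, so
\[
H_*(\cM_\infty)\cong H_*\big(\cN(P,P)\big)[t^{-1}][e^{-1}]\cong H_*(\Omega_{P,P})[e^{-1}]=H_*(\Omega_{P,P}),
\]
where the second isomorphism is Theorem B. Thus the composite
\[
\cM_\infty\longrightarrow\Omega B\cM_P\longrightarrow\Omega_{P,P}
\]
is a homology isomorphism. It is compatible with left multiplication, so $\cM_P$ acts on $\cM_\infty$ by homology isomorphisms. The homotopy orbits of this action are contractible. By \cite[Proposition 2]{MS}, the first map is then a homology isomorphism. So the second is a homology isomorphism of loop spaces, and hence a weak equivalence.

\textit{Step 3: optimality.} Let $d=2n$. The relative Euler characteristic $\chi(K,M)$ of a cobordism $K:M\to M'$ is additive under composition. So it defines a homomorphism $\pi_1B\cC\to\mathbb{Z}$ at every base-point. This homomorphism takes the value $2$ on the disjoint union of a cylinder and $S^{2n}$.

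Suppose that $(K,M')$ is $n$-connected. Use $\mathbb{F}_2$ coefficients, and write $\chi_{<n}$ for the alternating sum of the Betti numbers in degrees less than $n$. Then $\chi_{<n}(K)=\chi_{<n}(M')$, and $H_i(K,M)=0$ for $i\geq n$ by duality. The exact sequence of $(K,M)$ gives
\[
\chi(K,M)=\chi_{<n}(M')-\chi_{<n}(M).
\]
So our homomorphism vanishes on every loop in a subcategory consisting of such cobordisms. The inclusion of such a subcategory is therefore never a weak equivalence on classifying spaces.
\end{proof}

\begin{thebibliography}{GMTW}

\bibitem[BL]{BL} D. Burghelea, R. Lashof,
\emph{The homotopy type of the space of diffeomorphisms. I},
Transactions of the American Mathematical Society \textbf{196} (1974), 1--36.

\bibitem[DHI]{DHI} D. Dugger, S. Hollander, D. Isaksen,
\emph{Hypercovers and simplicial presheaves},
Mathematical Proceedings of the Cambridge Philosophical Society \textbf{136} (2004), 9--51.

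\bibitem[DI]{DI} D. Dugger, D. Isaksen,
\emph{Topological hypercovers and $\mathbb{A}^1$-realizations},
Mathematische Zeitschrift \textbf{246} (2004), 667--689.

\bibitem[Eb]{Eb} J. Ebert,
\emph{A vanishing theorem for characteristic classes of odd-dimensional manifold bundles},
Journal f\"ur die reine und angewandte Mathematik \textbf{684} (2013), 1--29.

\bibitem[ERW]{ERW} J. Ebert, O. Randal-Williams,
\emph{Semisimplicial spaces},
Algebraic and Geometric Topology \textbf{19} (2019), 2099--2150.

\bibitem[GMTW]{GMTW} S. Galatius, I. Madsen, U. Tillmann, M. Weiss,
\emph{The homotopy type of the cobordism category},
Acta Mathematica \textbf{202} (2009), 195--239.

\bibitem[GRW1]{GRW1} S. Galatius, O. Randal-Williams,
\emph{Stable moduli spaces of high-dimensional manifolds},
Acta Mathematica \textbf{212} (2014), 257--377.

\bibitem[GRW2]{GRW2} S. Galatius, O. Randal-Williams,
\emph{Homological stability for moduli spaces of high dimensional manifolds. II},
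Annals of Mathematics \textbf{186} (2017), 127--204.

\bibitem[GG]{GG} H. Gillet, D. Grayson,
\emph{The loop space of the $Q$-construction},
Illinois Journal of Mathematics \textbf{31} (1987), 574--597.

\bibitem[GL1]{GL1} M. Gomez Lopez,
\emph{The homotopy type of the PL cobordism category. I},
arXiv:1608.06236.

\bibitem[GL2]{GL2} M. Gomez Lopez,
\emph{The homotopy type of the PL cobordism category. II},
Algebraic and Geometric Topology \textbf{25} (2025), 2613--2665.

\bibitem[GLK]{GLK} M. Gomez Lopez, A. Kupers,
\emph{The homotopy type of the topological cobordism category},
Documenta Mathematica \textbf{27} (2022), 2107--2182.

\bibitem[Gr]{Gr} D. Grayson,
\emph{Higher algebraic $K$-theory. II (after Daniel Quillen)},
Lecture Notes in Mathematics \textbf{551}, Springer, 1976, 217--240.

\bibitem[HP]{HP} A. Haefliger, V. Poenaru,
\emph{La classification des immersions combinatoires},
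Publications Math\'ematiques de l'IH\'ES \textbf{23} (1964), 75--91.

\bibitem[HM]{HM} M.W. Hirsch, B. Mazur,
\emph{Smoothings of piecewise linear manifolds},
Princeton University Press, Princeton, 1974.

\bibitem[Hu]{Hu} J.F.P. Hudson,
\emph{Extending piecewise linear isotopies},
Proceedings of the London Mathematical Society (3) \textbf{16} (1966), 651--668.

\bibitem[KS]{KS} R.C. Kirby, L.C. Siebenmann,
\emph{Foundational essays on topological manifolds, smoothings, and triangulations},
Princeton University Press, Princeton, 1977.

\bibitem[Kr]{Kr} M. Kreck,
\emph{Surgery and duality},
Annals of Mathematics \textbf{149} (1999), 707--754.

\bibitem[Ku]{Ku} A. Kupers,
\emph{Proving homological stability for homeomorphisms of manifolds},
arXiv:1510.02456.

\bibitem[MW]{MW} I. Madsen, M. Weiss,
\emph{The stable moduli space of Riemann surfaces: Mumford's conjecture},
Annals of Mathematics \textbf{165} (2007), 843--941.

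\bibitem[MS]{MS} D. McDuff, G. Segal,
\emph{Homology fibrations and the ``group-completion'' theorem},
Inventiones Mathematicae \textbf{31} (1976), 279--284.

\bibitem[No]{No} R.A. Norman,
\emph{Dehn's lemma for certain $4$-manifolds},
Inventiones Mathematicae \textbf{7} (1969), 143--147.

\bibitem[Qu]{Qu} F. Quinn,
\emph{The stable topology of $4$-manifolds},
Topology and its Applications \textbf{15} (1983), 71--77.

\bibitem[Ti]{Ti} U. Tillmann,
\emph{On the homotopy of the stable mapping class group},
Inventiones Mathematicae \textbf{130} (1997), 257--275.

\bibitem[Wa1]{Wa1} C.T.C. Wall,
\emph{Finiteness conditions for CW-complexes},
Annals of Mathematics \textbf{81} (1965), 56--69.

\bibitem[Wa2]{Wa2} C.T.C. Wall,
\emph{Geometrical connectivity. I},
Journal of the London Mathematical Society (2) \textbf{3} (1971), 597--604.

\end{thebibliography}

\end{document}
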